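# The fixed points of branching random walks in $\mathbb R^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all locally finite point processes whose law is preserved by a supercritical branching random walk on $\mathbb R^d$ with light-tailed displacements. The result holds in every dimension, for lattice and non-lattice walks, and includes the boundary case. It answers, for these walks, a question of Chen, Garban and Shekhar. It also gives all fixed points of branching Brownian motion in $\mathbb R^d$ with any drift. The proof shows that the intensity of entire genealogical clans solves Deny's convolution equation.

## 1. Introduction

Let $\Xi$ be a finite point process on $\mathbb R^d$. In one step of the branching random walk (BRW), each particle $x$ is replaced by $x+\Xi_x$, where the $\Xi_x$ are independent copies of $\Xi$. A *fixed point* is an almost surely locally finite point process whose law is preserved by this step.

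**Known results.** Liggett [11] treated systems without branching. Branching with mean one was treated by Bramson, Cox and Greven [4] and by Rapenne [16]. For supercritical branching, the best results I know are one-dimensional.

- Kabluchko [9] classified the fixed points of BRW on $\mathbb R$ that have locally finite intensity. This excludes the boundary case (critical drift), where non-empty fixed points have infinite intensity.
- Chen, Garban and Shekhar [6] classified the fixed points of branching Brownian motion (BBM) on $\mathbb R$ with critical drift, assuming that there is a rightmost particle.
- Chen, Chowdhury, Shekhar and Zhu [5] removed that assumption in 2026, for BBM on $\mathbb R$ with critical or supercritical drift.

The last two papers rely on Bramson's estimates for the one-dimensional F-KPP equation. The question for branching random walks, lattice walks included, is raised in [6, §1.4].

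**What is new.** Theorem 1 answers that question in every dimension, under assumptions (A1)–(A3) below. It assumes nothing about the fixed point beyond local finiteness. To my knowledge the following cases are all new: the boundary case on $\mathbb R$, the removal of Kabluchko's intensity assumption for BRW, and dimensions $d\ge2$, even for BBM. Heavy-tailed displacements and domains of attraction are not treated.

**Method.** We follow the scheme that Molchanov and Stucki [14, §§3, 4.1, 4.2] use for non-branching particle systems, which builds on [8, 11]. They write stationarity as a convolution equation, separate a mixture of exponential solutions into single exponentials, and study each exponential through a tilted measure seen from one point.

Obstacles to a convolution equation for branching systems are discussed in [5, 6]. We avoid them by deriving the equation for the intensity of whole clans, on a space-time group. Clans and backward trees come from Kallenberg [10] and Liemant, Matthes and Wakolbinger [12]. We also use the spine of Lyons [13] and Tanaka's path decomposition [17].

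## 2. Results

Let $\mu$ be the intensity of $\Xi$ and let $\kappa(\lambda)=\log\int e^{\lambda\cdot x}\mu(dx)$. We assume:

- **(A1)** $\mathbb E|\Xi|>1$, and $\mathbb E|\Xi|^{1+\delta}<\infty$ for some $\delta>0$.
- **(A2)** $\kappa(\lambda)<\infty$ for all $\lambda\in\mathbb R^d$.
- **(A3)** $\mu\{x:e\cdot x>0\}>0$ for every unit vector $e$.

Siblings may be dependent, and $\Xi$ may be empty. Put
$$\Gamma=\{\lambda:\ \kappa(\lambda)=0,\ \lambda\cdot\nabla\kappa(\lambda)\ge0\}.$$
The sets $\{\kappa=0\}$ and $\Gamma$ are compact and do not contain $0$.

Fix $a\in\operatorname{supp}\mu$, and let $G$ be the closed group generated by $\operatorname{supp}\mu-a$. By (A3), $G$ spans $\mathbb R^d$, so $\mathbb T=\mathbb R^d/G$ is a compact torus. It is a single point in the non-lattice case. Let $m$ be Haar measure on $G$, transported to its cosets by translation. Write $B_r$ for the closed ball of radius $r$ about $0$, and fix $R$ such that every coset of $G$ meets $B_{R-1}$.

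### The clusters

Let $\kappa(\lambda)=0$. A *step* $\omega$ is the family tree of one particle, with one child marked and the strict descendants of that child deleted. Let $X(\omega)$ be the displacement of the marked child. Using a BRW started from the origin, define a probability on steps by
$$\pi(F)=\mathbb E\sum_{v\text{ in generation }1}e^{\lambda\cdot x_v}F(\text{the step obtained by marking }v).$$

For a sequence of steps $(\omega_k)_{k\ge1}$, put
$$X_k=X(\omega_k),\qquad S_k=X_1+\dots+X_k,\qquad Z_k=(k,S_k),\qquad T_k=\lambda\cdot S_k .$$
The sequence encodes a tree in space-time $\mathbb Z\times\mathbb R^d$. Its root is at $(0,0)$. The $k$-th ancestor of the root is at $-Z_k$ and carries the step $\omega_k$, whose marked child is the $(k-1)$-th ancestor. Let $\mathcal D$ be the configuration of this tree at time $0$, and let $W=\sum_{x\in\mathcal D}e^{\lambda\cdot x}$.

Under $\hat P=\pi^{\otimes\mathbb N}$, $T$ is a non-degenerate random walk with drift $\lambda\cdot\nabla\kappa(\lambda)$. Let
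$$E_j=\{T_j\le T_i\text{ for }0\le i\le j\},\qquad E_j^+=\{0<T_j\le T_i\text{ for }1\le i\le j\}.$$
For $\lambda\in\Gamma$, time reversal gives $\sum_{j\ge1}\hat P(E_j^+)=\hat P(\sup_jT_j>0)=1$. Thus $\sum_{j\ge1}\pi^{\otimes j}|_{E_j^+}$ is a probability on finite blocks of steps. Let $P^\uparrow$ be the law of an infinite concatenation of independent such blocks, and set
$$M_\lambda=\sum_{j\ge0}\pi^{\otimes j}|_{E_j}\otimes P^\uparrow .$$
For zero drift this is an infinite measure, analogous to the Brownian measure of Najnudel, Roynette and Yor [15].

For a coset $\alpha\in\mathbb T$, define a measure on non-empty configurations by
$$\ell_{\lambda,\alpha}(F)=c_\lambda\int_\alpha e^{-\lambda\cdot x}\,M_\lambda\!\left[\frac{F(x+\mathcal D)}{W}\right]m(dx).\tag{1}$$
Section 6 shows that $W<\infty$ almost everywhere, and that $c_\lambda\in(0,\infty)$ can be chosen so that $\ell_{\lambda,0}\{\eta:\eta(B_R)>0\}=1$. In particular, $0<M_\lambda[1/W]<\infty$.

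The superposition of a Poisson process with intensity $\ell_{\lambda,\alpha}$ is therefore a decorated Poisson process. Its centres have intensity proportional to $e^{-\lambda\cdot x}m(dx)$. Its decoration is $\mathcal D$ under the probability proportional to $W^{-1}M_\lambda$.

Given a random finite measure $Q$ on $\Gamma\times\mathbb T$, sample a Poisson process of configurations with intensity $\int\ell_{\lambda,\alpha}\,Q(d\lambda,d\alpha)$. Let $\theta_Q$ be its superposition.

**Theorem 1.** *Assume (A1)–(A3). The map $\operatorname{Law}(Q)\mapsto\operatorname{Law}(\theta_Q)$ is a bijection between:*

- *the laws of random finite measures on $\Gamma\times\mathbb T$ that are invariant under the rotation $(\lambda,\alpha)\mapsto(\lambda,\alpha+a)$; and*
- *the laws of fixed points of the BRW.*

**Corollary 2.** *Let $d=1$. If $\inf\kappa>0$, the only fixed point is empty. Otherwise $\Gamma$ consists of the zero of $\kappa$ farthest from $0$, and the following hold.*

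1. *In the non-lattice case, the almost surely non-empty fixed points are exactly the independent random shifts of one decorated Poisson process.*
2. *If $G=h\mathbb Z$, fixed points correspond bijectively to laws of random finite measures on $\mathbb R/h\mathbb Z$ that are invariant under rotation by $a$.*

The boundary case is $\inf\kappa=0$.

**Corollary 3.** *Consider binary BBM in $\mathbb R^d$ with branching rate $1$ and drift $-\beta$. Let $\Xi$ be its configuration at time $1$. The laws of locally finite point processes that are preserved at all times correspond bijectively, through $Q\mapsto\theta_Q$, to the laws of random finite measures on*
$$\Gamma=\{\lambda:\ |\lambda-\beta|^2=|\beta|^2-2,\ |\lambda|\ge\sqrt2\}.$$

For $d=1$ this recovers the classification in [5]. For $d\ge2$ and $|\beta|>\sqrt2$, the set $\Gamma$ is a closed spherical cap. Its rim gives fixed points of the critical type, although the drift is supercritical.

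## 3. Clans are conditionally Poisson

A *forest* is a set of particles $v$ with positions $z_v=(t_v,x_v)\in\mathbb Z\times\mathbb R^d$, finitely many in each compact set, together with a parent relation. We give particles independent uniform labels, and record with each particle its own label and its parent's. Forests are then marked point measures and form a standard Borel space.

A *clan* is a non-empty forest in which every particle has a parent and any two particles have a common ancestor. We use the following notation.

- A *window* is a compact set $\Delta\subset\mathbb Z\times\mathbb R^d$, and $[\Delta]$ is the set of forests with a particle in $\Delta$.
- A measurable function $\Phi$ with values in $[0,1]$ is *local* if, for some window $\Delta$, it depends only on the marked particles in $\Delta$ and vanishes off $[\Delta]$. Countably many local indicators determine a measure on clans that is finite on all sets $[\Delta]$.
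- $P_z$ is the law of the BRW tree started at $z$, and $\tau_z$ translates a measure by $z$.
- The kernel $K_n$ erases everything after time $n$ and grows independent BRWs from the particles at time $n$. An outcome that is not locally finite is sent to a cemetery point. A measure $L$ on forests is *branching* if $LK_n=L$ for all $n$.

Let $\theta$ be a fixed point. Kolmogorov's theorem gives a time-stationary random forest, with branching law, whose generations are distributed as $\theta$. It is a disjoint union of clans $c$. Let $\mathcal F_n$ be its history up to time $n$, and let $\mathcal T=\bigcap_n\mathcal F_n$. Using a regular conditional law, define
$$L=\mathbb E\Big[\sum_c\delta_c\,\Big|\,\mathcal T\Big],\qquad L_k=\sum_{v:\,t_v=-k}P_{z_v}.$$
The law of $L$ is invariant under time shifts. Almost surely $L$ is branching, because $\mathcal T\subset\mathcal F_n$ and $K_n$ acts on each clan separately.

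**Lemma 4.** *For every window $\Delta$ and every local $\Phi$, as $k\to\infty$,*
$$\sup_{t_v=-k}P_{z_v}[\Delta]\to0\quad\text{and}\quad L_k\Phi\to L\Phi<\infty\qquad\text{in probability}.$$
*Given $\mathcal T$, the clans form a Poisson process with intensity $L$.*

*Proof.* Choose $r$ with $p=\mathbb P(\Xi(B_r)\ge2)>0$, and let $\Delta'=\Delta+\{1\}\times B_r$. Consider a particle $v$ at time $-k$. By translation invariance, with conditional probability at least $pP_{z_v}[\Delta]^2$ it has two children whose trees both meet $\Delta'$. In that event $v$ is the most recent common ancestor of two particles of $\Delta'$.

There are only finitely many such ancestors, so the probability that one lives at time $-k$ tends to $0$. Hence $\mathbb E\sup_vP_{z_v}[\Delta]^2\to0$.

For $0<s<1$, let $\Pi_s=\prod_c(1-s\Phi(c))>0$. For large $k$, the partition of the particles of a window by their ancestor at time $-k$ is their partition into clans. Bounded convergence and backward martingale convergence therefore give
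$$\prod_{t_v=-k}(1-sP_{z_v}\Phi)\longrightarrow\mathbb E[\Pi_s\mid\mathcal T]>0\quad\text{in }L^1 .$$
By the first part, $L_k\Phi$ converges in probability to a finite limit $\Lambda$, and $\mathbb E[\Pi_s\mid\mathcal T]=e^{-s\Lambda}$. As $s\downarrow0$, $(1-\Pi_s)/s$ increases to $\sum_c\Phi(c)$. Thus $\Lambda=L\Phi$, and we have obtained the Poisson generating functional. ∎

## 4. The convolution equation

**Lemma 5.** *Almost surely, $L=\int\tau_{(1,x)}L\;\mu(dx)$.*

*Proof.* Fix a local $\Phi$ with window $\Delta$, and put $f_k(x)=(\tau_{(1,x)}L_k)[\Delta]$. We first find a constant $C$ and a finite random variable $J$ such that
$$f_k(x)\le Je^{C|x|}\qquad\text{for all }k\ge0,\ x\in\mathbb R^d.\tag{2}$$

By (A3) and compactness, there are $0<\varepsilon<1\le r$ with the following property. For every unit vector $e$, with probability at least $\varepsilon$, $\Xi$ has a point $y\in B_r$ with $e\cdot y\ge\varepsilon$.

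Aim such a step at a target at distance $D$. The new distance is at most $\max(D-\varepsilon/2,r')$, where $r'=r+r^2/\varepsilon$. So for $n\ge2|x|/\varepsilon$, a particle at $0$ has a generation-$n$ descendant in $x+B_{r'}$ with probability at least $\varepsilon^n$. With $\Delta_n=\Delta+\{n-1\}\times B_{r'}$, this gives
$$f_k(x)\le\varepsilon^{-n}L_k[\Delta_n]\qquad(n\ge2|x|/\varepsilon).\tag{3}$$

If $\nu$ is the number of particles in $\Delta_0$, then
$$e^{-L_k[\Delta_0]/2}\ge\prod_{t_v=-k}\big(1-\tfrac12P_{z_v}[\Delta_0]\big)\ge\mathbb E[2^{-\nu}\mid\mathcal F_{-k}].$$
The right side is positive and has a positive limit almost surely. Hence $\zeta_n=\sup_{k\ge-n}L_k[\Delta_n]$ is a stationary sequence of finite random variables.

By the ergodic theorem, for some random finite $J'$ the set $\{n\ge0:\zeta_n\le J'\}$ has positive density. It therefore meets $[j,2j]$ for all large $j$. Choosing $n$ from this set in (3) proves (2).

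Now take $k$ large. For a finite configuration $\xi$, let $\Psi_k(\xi)$ be the value of $L_k\Phi$ when the children of every particle at time $-k$ are given the displacements $\xi$. Then
$$L_k\Phi=\int\Psi_k(\xi)\,\mathbb P(\Xi\in d\xi),\qquad \Psi_k(\xi)\le\sum_{x\in\xi}f_k(x).$$
The function $\Phi$ is additive over the children's trees unless at least two of them meet $\Delta$. Summing over ordered pairs of distinct atoms of $\xi$, we get
$$\Big|\Psi_k(\xi)-\sum_{x\in\xi}(\tau_{(1,x)}L_k)\Phi\Big|\le\sum_{x,x'}f_k(x)\sup_{t_v=-k}P_{z_v+(1,x')}[\Delta].$$
By Lemma 4, $\Psi_k(\xi)\to\sum_{x\in\xi}(\tau_{(1,x)}L)\Phi$ in probability for each $\xi$. Along a subsequence, this holds almost everywhere in the pair (forest, $\xi$). By (2) and (A2), dominated convergence in $\xi$ yields $L\Phi=\int(\tau_{(1,x)}L)\Phi\,\mu(dx)$. Let $\Phi$ range over a countable determining family. ∎

For $\alpha\in\mathbb T$, let $H_\alpha=\{(n,x):x\in\alpha+na\}$, with the measure $m$ on each time slice. The set $H=H_0$ is the closed group generated by $\{1\}\times\operatorname{supp}\mu$, and the $H_\alpha$ are its cosets. Under a branching measure, almost every clan lies in a single $H_\alpha$.

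Let $\kappa(\lambda)=0$. A *$(\lambda,\alpha)$-measure* is a branching measure $L'$ on clans in $H_\alpha$ that is finite on every $[\Delta]$ and satisfies
$$L'(A+z)=e^{-\lambda\cdot x}L'(A)\qquad\text{for all }z=(n,x)\in H.\tag{4}$$

**Proposition 6.** *Almost surely $L=\int L^{\lambda,\alpha}\,q(d\lambda,d\alpha)$, where $q$ is a finite measure on $\{\kappa=0\}\times\mathbb T$ and $L^{\lambda,\alpha}$ is a $(\lambda,\alpha)$-measure.*

We use **Deny's theorem** [7]. Let $\sigma$ be a positive Radon measure on a second countable locally compact abelian group, and suppose that its support generates a dense subgroup. Then every positive Radon solution of $\nu=\nu*\sigma$ has a Haar density that is a mixture of continuous homomorphisms $\chi$ into $(0,\infty)$ satisfying $\int\chi(-z)\sigma(dz)=1$.

*Proof.* Let $A\subset[\Delta]$ be a Borel set of clans. The function $z\mapsto L(A+z)$ is locally bounded on $H$. By Lemma 5 it solves Deny's equation for $\sigma=\delta_1\otimes\mu$. So, for some measure $q_A$,
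$$L(A+(n,x))=\int e^{n\kappa(\lambda)-\lambda\cdot x}q_A(d\lambda)\qquad\text{for $m$-a.e. }(n,x)\in H.\tag{5}$$
Choosing $x\in B_R$ gives
$$\int e^{n\kappa(\lambda)-R|\lambda|}q_A(d\lambda)\le L[\Delta+\{n\}\times B_R].$$
The right side is a finite stationary sequence. Almost surely, for all windows at once, its lower limits as $n\to\pm\infty$ are finite. Hence $q_A$ is finite and is carried by the compact set $\{\kappa=0\}$.

By Stone–Weierstrass, the functions $\lambda\mapsto e^{-\lambda\cdot x}$, $x\in G$, determine finite measures on that set. So $q_A$ is unique. It follows that $A\mapsto q_A$ is countably additive on each $[\Delta]$, and that
$$q_{A+z}(d\lambda)=e^{-\lambda\cdot x}q_A(d\lambda)\qquad(z=(n,x)\in H).\tag{6}$$

A positive bimeasure on standard Borel spaces extends to a measure on the product [2, Ch. 2]. Thus $q_A=\tilde q(A\times\cdot)$ for a $\sigma$-finite measure $\tilde q$. Let $\tilde L$ be its first marginal. Applying (5) and (6) to a countable determining class gives $\tau_{-z}L=\tau_{-z}\tilde L$ for almost every $z$. Hence $L=\tilde L$.

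Disintegrate $\tilde q$ with respect to $\lambda$ and the coset $\alpha$ of the clan. As base measure $q$, use the image of a finite measure equivalent to $\tilde q$. Almost every component $L^{\lambda,\alpha}$ is finite on all $[\Delta]$. By (6) and Fubini, almost every component satisfies (4) for almost every $z$. The set of such $z$ is a subgroup of full measure, so it is $H$.

Finally, for each $x\in G$ the measure $\tau_{(0,-x)}L=\int e^{-\lambda\cdot x}L^{\lambda,\alpha}\,dq$ is branching. It remains so when $\alpha$ is restricted to a Borel set. Stone–Weierstrass and a countable determining class give $L^{\lambda,\alpha}K_n=L^{\lambda,\alpha}$ almost everywhere. ∎

## 5. Uniqueness for a given exponent

Fix $\lambda$ with $\kappa(\lambda)=0$. Constants may depend on $\lambda$ and on the measure under study.

**Proposition 7.** *If $\lambda\notin\Gamma$, the only $(\lambda,\alpha)$-measure is $0$. If $\lambda\in\Gamma$, any two non-zero $(\lambda,\alpha)$-measures are proportional.*

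### 5.1 Random walk estimates

The *brood* of $\omega_k$ is its first generation, including the mark. Let $V_k=\sum_ye^{\lambda\cdot(y-X_k)}$, summed over the displacements $y$ of the unmarked children. For $0<s\le1$, Jensen's inequality and Cauchy–Schwarz give
$$\hat EV_1^s\le\mathbb E\Big(\sum_{x\in\Xi}e^{|\lambda||x|}\Big)^{1+s}\le\big(\mathbb E|\Xi|^{1+2s}\big)^{1/2}\Big(\int e^{4|\lambda||x|}\mu(dx)\Big)^{1/2}.$$
We may therefore fix $s\in(0,1/2]$ with $\hat EV_1^{2s}<\infty$.

The variable $X_1$ has all exponential moments. So the event $\mathcal A_n=\{\max_{k\le n}|X_k|\le n\}$ satisfies $\hat P(\mathcal A_n^c)\le Ce^{-n}$.

Write $\underline T_n=\min_{0\le k\le n}T_k$. When $T$ has zero drift, we use these standard facts about centred, non-degenerate walks of finite variance. For $b,t\ge0$ and $n\ge1$:

- **(R1)** $\hat P(\underline T_n\ge-b)\le C(1+b)n^{-1/2}$.
- **(R2)** $\hat P(\underline T_n\ge-b,\ t\le T_n+b\le t+1)\le C(1+b)(1+t)n^{-3/2}$.
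- **(R3)** $\hat E[1+b+T_n;\ \underline T_n\ge-b]\le C(1+b)$.
- **(R4)** $\hat P(\underline T_n\ge0,\ T_n\ge\sqrt n)\ge cn^{-1/2}$ for large $n$.

See [1, §2] for (R1) and (R2). Fact (R3) holds because the ladder-height renewal function is harmonic for the killed walk and is comparable to $1+x$. Fact (R4) follows from the $n^{-1/2}$ asymptotics for staying positive and convergence to the Brownian meander [3]. Lattice walks are allowed in all four.

By (R2) and independence of the last step, in the zero-drift case
$$\hat E\big[(e^{-T_{k-1}}V_k)^s(1+T_k);\ \underline T_k\ge0\big]\le Ck^{-3/2}.\tag{7}$$

### 5.2 The clan seen from a particle

Let $L$ now denote a $(\lambda,\alpha)$-measure. For a particle $v$ of a clan $c$, let $\omega(c,v)$ be the sequence of steps along its ancestral line. It encodes the clan seen from $v$, without the strict descendants of $v$.

Let $N=\mathcal D(B_{2R})$. There is a $\sigma$-finite measure $M$ on step sequences such that
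$$\int L(dc)\sum_{v\in c}F(z_v,\omega(c,v))=\int_{H_\alpha}e^{-\lambda\cdot x}M[F(z,\cdot)]\,m(dz),\qquad M[1/N]<\infty.\tag{8}$$
Indeed, the sum of $1/N(\omega(c,v))$ over the particles in $\{0\}\times B_R$ is at most $1$. So for every Borel set $A$, the measure $\int L(dc)\sum_ve^{\lambda\cdot x_v}(\mathbf 1_A/N)(\omega(c,v))\,\delta_{z_v}$ is locally finite. By (4) it is $H$-invariant, and hence a multiple of $m$. This gives (8).

The strict descendants of $v$ form an independent BRW. Thus $M$ determines the Campbell measure $\int L(dc)\sum_v\delta_{(c,v)}$, and so it determines $L$.

In (8), sum first over the parent of $v$. By the branching property, the left side equals
$$\int_{H_\alpha}e^{-\lambda\cdot x}m(dz)\int\pi(d\omega_1)\int M(d\omega)\,e^{-\lambda\cdot X_1}F\big(z+(1,X_1),(\omega_1,\omega)\big).$$
Translating $z$ gives
$$M=\pi\otimes M.\tag{9}$$
Since $M$ may be infinite, (9) alone does not determine it. We need a bound on the whole clan.

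Let $\rho(z)=(d+2)\log(1+|z|)$, which is symmetric and subadditive, and write $\rho_n=\rho(Z_n)$. By (4), the $L$-measure of clans that meet the unit cube at $(n,x)\in\mathbb Z^{1+d}$ is at most $Ce^{-\lambda\cdot x}$. For each $b$, these bounds are summable over the cubes that meet $\{\lambda\cdot x-\rho(z)>-b\}$. By Borel–Cantelli, almost every clan has finitely many particles in each such region. This property is unchanged by moving the origin, so it holds $M$-almost everywhere.

Call a particle *$n$-old* if it belongs to the tree encoded by $(\omega_k)_{k>n}$, which is rooted at the $n$-th ancestor. Otherwise call it *$n$-young*. Put
$$Y_n=\sup_{v\ n\text{-old}}\big(\lambda\cdot x_v-\rho(z_v)\big),\qquad U(r)=M(Y_0\le r).$$
Every particle is eventually young. Therefore
$$Y_0<\infty\quad\text{and}\quad Y_n\downarrow-\infty\qquad M\text{-a.e.}\tag{10}$$
By (9) and subadditivity of $\rho$, every $F=F(\omega_1,\dots,\omega_n)\ge0$ satisfies
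$$\hat E[F\,U(r+T_n-\rho_n)]\le M[F;\,Y_n\le r]\le\hat E[F\,U(r+T_n+\rho_n)].\tag{11}$$

For $n\ge1$, let $\mathcal D_n$, $N_n$ and $W_n$ be the contributions of the $n$-young particles to $\mathcal D$, $N$ and $W$. Then
$$N_n\le CW_n,\qquad\hat E[W_n\mid\text{broods}]=1+\sum_{k\le n}e^{-T_{k-1}}V_k.\tag{12}$$
For a large constant $r_1$, the condition $Y_n\le-r_1$ implies $N=N_n$. So (11) gives
$$\hat E\left[\frac{U(T_n-\rho_n-r_1)}{N_n}\right]\le M[1/N]<\infty\qquad(n\ge1).\tag{13}$$
By (A3), $T_n-\rho_n$ exceeds any given level with positive probability for a suitable $n$. Hence $U(r)<\infty$ for all $r$.

### 5.3 Negative drift

Suppose that $\lambda\cdot\nabla\kappa(\lambda)<0$. We show that $M=0$.

For functions of the form $g(z)=r+\rho(z-w)$, put
$$h(g)=M\big(\lambda\cdot x_v\le g(z_v)\text{ for all }v\big).$$
Then $h(g)\le U(g(0))<\infty$, and $h(g)=0$ if $g(0)<0$. Let $g_n(z)=g(z-Z_n)+T_n$, and let $A_n(g)$ be the event that all $n$-young particles satisfy the constraint. By (9),
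$$h(g)=\hat E[h(g_n);A_n(g)],\qquad |g_n-g-T_n|\le\rho_n.\tag{14}$$

*Step 1: $h$ grows at most exponentially.* There is $\gamma>1$ with $\kappa(\gamma\lambda)<0$. For small $\eta>0$, we then have $\int e^{\gamma\lambda\cdot x+\eta(1+|x|)}\mu(dx)<1$. A BRW from one particle therefore satisfies $\mathbb E\sum_ve^{\gamma\lambda\cdot x_v+\eta|z_v|}<\infty$. In particular, $\sup_v(\lambda\cdot x_v+\rho(z_v))<\infty$ almost surely.

So we can choose $n$ and $r_0>0$ such that, with some probability $p>0$, we have $T_n-\rho_n\ge1$ and all $n$-young particles satisfy $\lambda\cdot x_v+\rho(z_v)\le r_0$. If $g(0)\ge r_0$, then (14) gives $h(g)\ge p\,h(g+1)$. Iterating,
$$h(g+t)\le p^{-1-t}h(g)\qquad(t\ge0,\ g(0)\ge r_0).\tag{15}$$

*Step 2: for some $b\ge r_0$,*
$$h(g-b)\le\tfrac12h(g)\qquad\text{for all }g.\tag{16}$$
If $g(0)<r_0$, the left side vanishes. Otherwise let $\sigma=\inf\{k:T_k+\rho_k>b\}$. By (14), $h(g_n-b)$ is a $\hat P$-submartingale, integrable by (15). So $h(g-b)\le\hat E\,h(g_{\sigma\wedge n}-b)$.

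On $\{\sigma>n\}$, the integrand is at most $h(g)\mathbf 1\{g(0)+T_n+\rho_n\ge0\}$, whose expectation tends to $0$. On $\{\sigma=k\}$, we have $T_k+\rho_k-b\le C(1+|X_k|)$. By (15) and Cauchy–Schwarz,
$$h(g-b)\le C\,h(g)\sum_{k\ge1}\hat P(T_k+\rho_k>b)^{1/2},$$
with $C$ independent of $g$ and $b$. For each $\eta>0$, $\rho_k\le C_\eta+\eta\sum_{i\le k}(1+|X_i|)$. Chernoff's bound therefore gives $\hat P(T_k+\rho_k>b)\le Ce^{-c(k+b)}$. This proves (16) for large $b$.

*Step 3.* Take $g=r+\rho$. By (10), (16) and (14),
$$U(r)=\lim_nM(Y_0\le r,\ Y_n\le r-b)=\lim_n\hat E[h(g_n-b);A_n(g)]\le\tfrac12U(r).$$
Hence $U=0$ and $M=0$.

### 5.4 Non-negative drift

Let $E_\infty=\{T_k>0\text{ for all }k\ge1\}$. We claim that
$$T_n\to\infty\quad M\text{-a.e.},\qquad M(E_\infty)<\infty.\tag{17}$$

*Positive drift.* Under $\hat P$, almost surely $T_n-\rho_n\to\infty$ and $\sum_ke^{-T_{k-1}}V_k<\infty$. By (12), $\sup_nN_n<\infty$. Fatou's lemma in (13) shows that $M$ is finite. By (9), $M$ is then a multiple of $\hat P$, and (17) follows.

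*Zero drift.* Use (12), conditional Jensen, the Markov property at time $k$, (R1) and (7). They give
$$\hat E[N_n^s;\underline T_n\ge0]\le Cn^{-1/2}+C\sum_{k\le n}k^{-3/2}(n-k+1)^{-1/2}\le Cn^{-1/2}.$$
By (R4) and Markov's inequality, there is a constant $C_1$ such that, for large $n$,
$$\hat P(T_n\ge\sqrt n,\ N_n\le C_1,\ \mathcal A_n)\ge c\,n^{-1/2}.$$
On $\mathcal A_n$ we have $\max_{k\le n}\rho_k\le C\log n$. So (13) gives $U(\sqrt n/2)\le C\sqrt n$, and hence
$$U(r)\le C(1+r^+).\tag{18}$$

Fix $r\ge0$. Let $n$ be a large power of $2$, put $b=n^{1/8}$, and let $F_n=\{T_k\le b\text{ for some }k\in[n/2,n]\}$. The condition $Y_0\le r$ implies $T_k\ge-r-\rho_k$ for all $k$. On $\mathcal A_n$ it therefore implies $\underline T_n\ge-b$. By (11) and (18),
$$M(F_n,\,Y_0\le r)\le C\hat E[1+b+T_n;\,F_n,\,\underline T_n\ge-b]+C\hat E[1+r+|T_n|+\rho_n;\,\mathcal A_n^c].$$
The second term is exponentially small. For the first, stop at the first $k\ge n/2$ with $T_k\le b$, and apply (R3) and then (R1). The term is at most
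$$C(1+2b)\,\hat P(\underline T_{n/2}\ge-b)\le Cn^{-1/4}.$$
This is summable over powers of $2$. Since $r$ is arbitrary, $T_n\to\infty$ almost everywhere.

Also, by (10), (11) and (18),
$$M(E_\infty)=\lim_nM(E_\infty,\,Y_n\le0)\le C\liminf_n\hat E[1+T_n+\rho_n;\,\underline T_n\ge0].$$
This is finite by (R3), since $\hat E[\rho_n;\underline T_n\ge0]\to0$ by (R1) and Cauchy–Schwarz. So (17) holds.

*Identification of $M$.* Let $M^+=M|_{E_\infty}$. Decompose $M$ at the last minimum of $(T_k)_{k\ge0}$, and $M^+$ at the last minimum of $(T_k)_{k\ge1}$. By (9) and (17),
$$M=\sum_{j\ge0}\pi^{\otimes j}|_{E_j}\otimes M^+,\qquad M^+=\sum_{j\ge1}\pi^{\otimes j}|_{E_j^+}\otimes M^+ .$$
Since $M^+$ is finite, iterating the second identity gives $M^+=M(E_\infty)P^\uparrow$. Hence $M=M(E_\infty)M_\lambda$. This proves Proposition 7. ∎

## 6. Existence

**Proposition 8.** *For $\lambda\in\Gamma$ and $\alpha\in\mathbb T$, there is a non-zero $(\lambda,\alpha)$-measure $L_{\lambda,\alpha}$. Its time-$0$ marginal, restricted to non-empty configurations, is $\ell_{\lambda,\alpha}$.*

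*Proof.* *Step 1: $M_\lambda$ satisfies (9).* We have
$$\pi\otimes M_\lambda=\sum_{j\ge1}\pi^{\otimes j}|_{\{T_j\le T_i,\ 1\le i\le j\}}\otimes P^\uparrow .$$
The parts with $T_j\le0$ are the terms $j\ge1$ of $M_\lambda$. The parts with $T_j>0$ add up to $P^\uparrow$, which is the term $j=0$.

For positive drift, $M_\lambda$ has mass at most $\sum_j\hat P(T_j\le0)<\infty$. It is then a multiple of $\hat P$.

*Step 2: the tree is locally finite.* We claim that $\sum_ke^{-T_{k-1}}V_k<\infty$ holds $M_\lambda$-almost everywhere. For positive drift this was noted above.

For zero drift, the renewal theorem for weak descending ladder heights gives
$$M_\lambda(\inf T\ge-r)=\sum_j\hat P(E_j,\,T_j\ge-r)\le C(1+r).$$
Since $P^\uparrow=M_\lambda|_{E_\infty}$, Step 1 and (7) give $P^\uparrow[(e^{-T_{k-1}}V_k)^s]\le Ck^{-3/2}$. The claim follows under $P^\uparrow$, and hence under $M_\lambda$.

Attach an independent BRW to the root, and call the resulting measure $\bar M$. Given the broods, the trees of the unmarked children are independent BRWs. By the claim, the sum of $e^{\lambda\cdot x_v}$ over any one generation has finite conditional mean. So $W<\infty$, and $\bar M$ is a measure on clans with a distinguished particle.

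*Step 3: forgetting the root.* Put $\mathcal C=\int_{H_\alpha}e^{-\lambda\cdot x}\,\tau_z\bar M\,m(dz)$. By Step 1 and the computation leading to (9),
$$\int\mathcal C(dc,du)\sum_{v\text{ child of }u}F(c,v)=\int\mathcal C(dc,dv)F(c,v).$$
Write $v\wedge w$ for the most recent common ancestor. Iterate this identity, and sum over the number of generations between $v$ and $v\wedge w$. We obtain
$$\int\mathcal C(dc,dv)\sum_{w\in c}F(c,v,w)=\int\mathcal C(dc,du)\sum_{v\wedge w=u}F(c,v,w).$$
The right side, and hence the left, is unchanged when the last two arguments of $F$ are swapped.

Choose a measurable probability $p(c,\cdot)$ on the particles of each clan, and define $L(F)=\int p(c,v)F(c)\,\mathcal C(dc,dv)$. By the symmetry, $\mathcal C$ is the Campbell measure of $L$. Consequently $L$ is non-zero, does not depend on $p$, and satisfies (4).

To see that $LK_n=L$, take $p$ supported on the particles up to time $n$ and depending only on them. Under $\tau_{(t,x)}\bar M$ with $t\le n$, all particles from time $n$ onwards reproduce as in the BRW, which gives the identity.

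Taking $p(c,v)$ proportional to $e^{\lambda\cdot x_v}$ on generation $0$, when that generation is non-empty, gives (1) without the factor $c_\lambda$.

*Step 4: $L[\Delta]<\infty$.* By (4), it suffices to take $\Delta=\{0\}\times B$ with $B$ a ball. We have
$$L[\Delta]=\int_{B\cap\alpha}e^{-\lambda\cdot x}M_\lambda\big[1/\mathcal D(B-x)\big]\,m(dx).$$
This is finite for positive drift. For zero drift, the term $j\ge1$ of $M_\lambda$ contributes at most
$$\int_{B\cap\alpha}e^{-\lambda\cdot x}\hat E\big[\mathbf 1_{E_j}/\mathcal D_j(B-x)\big]\,m(dx).$$
Put $b=(2d+2)\log j$ and split this expectation into three parts.

- The event $E_j\cap\{T_j\ge-b\}$ contributes at most $C(1+b)^2j^{-3/2}$, by time reversal and (R2) for $-T$.
- The event $\mathcal A_j^c$ contributes at most $Ce^{-j}$.
- On the remaining event, the ancestor's position $y=x-S_j$ lies in $D_j=\{y:\lambda\cdot y\ge b-C,\ |y|\le j^2+C\}$.

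For the third part, drop $\mathbf 1_{E_j}$, use the definition of $\pi^{\otimes j}$, and change variables from $x$ to $y$. The reciprocal counts add up to the indicator of meeting $\Delta$. This bounds the contribution by
$$\int_{D_j\cap(\alpha-ja)}e^{-\lambda\cdot y}P_{(-j,y)}[\Delta]\,m(dy)\le Ce^{-b}j^{2d}=Cj^{-2}.$$
All three bounds are summable. We may therefore choose $c_\lambda$ as in Section 2 and put $L_{\lambda,\alpha}=c_\lambda L$. ∎

## 7. Proofs of the main results

The construction is Borel in $(\lambda,\alpha)$. It also gives
$$\tau_{(n,y)}L_{\lambda,\alpha}=e^{\lambda\cdot y}L_{\lambda,\alpha+y-na}\qquad(n\in\mathbb Z,\ y\in\mathbb R^d).\tag{19}$$
Every window is covered by finitely many $H$-translates of $\{0\}\times B_R$. By (19), the normalisation and compactness of $\Gamma$, the quantity $L_{\lambda,\alpha}[\Delta]$ is bounded uniformly in $(\lambda,\alpha)$. For $\Delta^*=\{0\}\times B_{2R}$ it is also bounded away from $0$.

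Hence $L_Q=\int L_{\lambda,\alpha}\,dQ$ is finite on all sets $[\Delta]$ exactly when $Q$ is finite.

Let $A$ be the set of clans in $[\Delta^*]$ whose coset lies in a Borel set $E\subset\mathbb T$. For $x\in G$,
$$L_Q(A+(0,x))=\int e^{-\lambda\cdot x}\,\mathbf 1_E(\alpha)\,L_{\lambda,\alpha}[\Delta^*]\,dQ .$$
By Stone–Weierstrass, the Borel map $Q\mapsto L_Q$ is injective. By the Lusin–Souslin theorem, its inverse is Borel.

**Proof of Theorem 1.** Let $\theta$ be a fixed point. By Propositions 6–8, its conditional clan intensity is $L_Q$ for a random finite measure $Q$ on $\Gamma\times\mathbb T$. By Lemma 4, $\theta$ has the law of $\theta_Q$. Time-stationarity and (19) show that the law of $Q$ is rotation-invariant.

Conversely, let $Q$ have a rotation-invariant law. Given $Q$, take a Poisson process of clans with intensity $L_Q$. Finitely many clans meet each window, so their union is a forest. Applying $K_n$ independently to the clans preserves their Poisson law, so the law of the forest is branching. It is time-stationary by (19). Its generation $0$, which is $\theta_Q$, is therefore a fixed point.

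Finally, the law of a stationary branching forest is determined by the law of generation $0$. So the law of $\theta_Q$ determines the law of the process of clans. The law of a Cox process determines that of its directing measure. This gives the law of $L_Q$, and hence the law of $Q$. ∎

**Proof of Corollary 2.** The function $\kappa$ is strictly convex, tends to $\infty$ at $\pm\infty$, and has $\kappa(0)>0$. This identifies $\Gamma$, and the lattice statement is then Theorem 1.

In the non-lattice case, $Q$ is a random mass $Z\ge0$. The process is empty exactly when $Z=0$. By (19), multiplying the intensity by $Z>0$ is the same as shifting by $\lambda^{-1}\log Z$. ∎

**Proof of Corollary 3.** The time-$1$ configuration satisfies (A1)–(A3), with $G=\mathbb R^d$ and $\kappa(\lambda)=1+|\lambda|^2/2-\beta\cdot\lambda$. On $\{\kappa=0\}$ we have $\lambda\cdot\nabla\kappa(\lambda)=|\lambda|^2/2-1$, which identifies $\Gamma$. By Theorem 1, it remains to show that the BBM semigroup $(\mathsf P_t)$ preserves each $\ell_{\lambda,0}$.

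Under $L_{\lambda,0}$, interpolate every brood by a BBM over a unit time interval, using its conditional law given the endpoints. For $t\in[0,1]$, observe the resulting clan at times $t+\mathbb Z$ and shift time back by $t$. This defines a branching measure $L^t$ that satisfies (4).

A particle in a ball $B$ at time $n+t$ has a descendant in $B+B_1$ at time $n+1$ with probability bounded below, uniformly in $t$. Hence $L^t$ is carried by locally finite clans, and $\sup_tL^t[\Delta]<\infty$ for every window. By Proposition 7, $L^t=c(t)L_{\lambda,0}$ with $c$ bounded on $[0,1]$.

It follows that $\ell_{\lambda,0}\mathsf P_t=c(t)\ell_{\lambda,0}$ for all $t\ge0$, where $c$ is multiplicative and $c(1)=1$. Thus $c$ is periodic and bounded, which forces $c\le1$. Since $c(t)c(1-t)=1$ for $t\in[0,1]$, we get $c\equiv1$. ∎
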